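# Every bracket-generating system admits a smooth repulsive stabilizing feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rifford and Trélat proved that a nonholonomic distribution has a smooth repulsive stabilizing section if it carries a complete metric without singular minimizers. We remove this hypothesis, in every dimension and also for systems of non-constant rank. The singular set of our feedback has locally finite (n−1)-dimensional measure away from the target. For any given complete metric, the closed-loop trajectories can be made to converge exponentially and to minimize length up to a factor 1+ε.

## 1. Introduction

Let $M$ be a smooth connected manifold of dimension $n\ge2$. Fix $o\in M$ and put $M^*=M\setminus\{o\}$. Let $f_1,\dots,f_m$ be smooth vector fields whose Lie algebra spans every tangent space. They need not be independent, and their rank may vary. Consider the system
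$$\dot x=\sum_{i=1}^m u_if_i(x).\tag{1}$$
Following Rifford, a feedback $k:M\to\mathbb R^m$ is *smooth repulsive stabilizing* (SRS) at $o$, with respect to a closed set $S$, if:

1. $k$ is locally bounded on $M$ and smooth on $M\setminus S$;
2. the system $\dot x=\sum k_i(x)f_i(x)$ has a Carathéodory solution on $[0,\infty)$ from every point, all such solutions tend to $o$, and $o$ is Lyapunov stable;
3. every solution with $x(0)\ne o$ satisfies $x(t)\notin S$ for all $t>0$.

The constant solution at $o$ has to be excepted in 3, as it implicitly is in [RT], where $o\in S$. SRS sections of a distribution are defined in the same way.

### Previous results

The best existence results that I know are the following.

- Rifford [R4] proved *local* existence in dimension three. He discussed surfaces in [R3].
- Rifford and Trélat [RT] proved global existence, with $\dim_H S\le n-1$, when some complete smooth metric has *no nontrivial singular minimizer*. They also treated Martinet distributions in dimension three.

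The hypothesis of [RT] holds generically in rank at least three [CJT]. It fails for every rank-two distribution in dimension $n\ge4$, since these have singular arcs that are locally minimizing for every smooth metric [LS].

For general systems, weaker notions were available: semiconcave control-Lyapunov functions [R1], almost globally stabilizing feedbacks [R2], and patchy feedbacks [AB], whose trajectories cross the discontinuities.

The optimal synthesis of an arbitrary metric is hard to use. To my knowledge it is still open whether the endpoints of singular minimizers from a point form a null set. For singular curves that need not minimize, this was recently disproved [LRT].

### New results

**Theorem A.** *Every bracket-generating system (1) has an SRS feedback at every point $o$. Every bracket-generating distribution has an SRS section at every point $o$. In both cases $S$ is countably $(n-1)$-rectifiable, and $\mathcal H^{n-1}(S\cap K)<\infty$ for every compact $K\subset M^*$.*

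Hausdorff measures refer to any Riemannian metric on $M$.

Theorem A follows from a more precise statement. A *path* is a solution $\gamma$ of (1) on a compact interval, together with its bounded measurable control $u$. It is *singular* if $u$ is a critical point of the endpoint map, and *regular* otherwise.

A *weight* is a continuous function $a:M\to[1,3]$. It defines a length $\ell_a(\gamma)=\int a(\gamma)|u|\,dt$ and a distance $d_a$. We write $d=d_1$ and $V_a=d_a(o,\cdot)$. An *$a$-minimizer* is a nonconstant shortest path for $\ell_a$, parametrized so that $a|u|=1$. Subarcs are always nontrivial.

**Theorem B.** *Assume that $(M,d)$ is complete. Let $\varepsilon:M\to[0,\infty)$ be continuous and positive on $M^*$. There are a weight $a$, smooth on $M^*$, with $1\le a\le1+\varepsilon$, and a closed set $S\ni o$, such that the following hold for $V=V_a$.*

**(a)** *Every subarc of every $a$-minimizer from $o$ is regular. The interior points of these minimizers form exactly the set $M\setminus S$.*

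**(b)** *$V$ is locally semiconcave on $M^*$ and smooth on $M\setminus S$.*

**(c)** *Every compact subset of $S\setminus\{o\}$ is covered by finitely many smooth images of the closed $(n-1)$-ball.*

**(d)** *There is a Borel feedback $k$, SRS with respect to $S$, with $|k|=V/a$ on $M$ and $k_i=-a^{-2}Vf_iV$ on $M\setminus S$. Every Carathéodory solution satisfies $V(x(t))=e^{-t}V(x(0))$.*

In particular, for constant $\varepsilon>0$, every closed-loop solution satisfies
$$d(o,x(t))\le(1+\varepsilon)e^{-t}d(o,x(0)),\qquad \int_0^\infty|k(x(t))|\,dt\le(1+\varepsilon)\,d(o,x(0)).$$

Thus the hypothesis of [RT] is removed, and their dimension bound is strengthened to a measure bound.

### Method

As in [RT], the feedback is an optimal synthesis. The new step, in Section 4, is a weight that makes a family of good geodesics from $o$ slightly cheaper than their surroundings. This forces every minimizer from $o$ to begin along one of them. The weight need not be smooth at $o$, which is how the obstruction of [LS] is avoided.

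Transversality then excludes singular subarcs (Section 3) and controls the cut locus (Section 6). These two arguments are in the spirit of [Co, CJT] and of [Bu] respectively, and are proved in full here.

## 2. Preliminaries

Until the proof of Theorem A we assume that $d$ is complete. We use the following standard facts [ABB, Ch. 3]. Each $d_a$ induces the topology of $M$ and has compact closed balls. Paths from $o$ of bounded length, parametrized at constant speed, have subsequences converging uniformly to paths. The length $\ell_a$ is lower semicontinuous under this convergence. In particular, minimizers exist.

Put $h_i(x,p)=p\cdot f_i(x)$. A path is singular if and only if it has an *abnormal lift*: a nowhere zero covector curve $\lambda$ with
$$\dot\lambda=\sum u_i\vec h_i(\lambda),\qquad h_1(\lambda)=\dots=h_m(\lambda)=0.$$
This condition is unaffected by reparametrization, and by multiplying all the $f_i$ by a positive smooth function. A path with a regular subarc is regular.

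On an open set where $a$ is smooth, let $H_a=\frac1{2a^2}\sum h_i^2$. An *$a$-extremal* is an integral curve of $\vec H_a$ in $\{H_a=\frac12\}$. Its projection, with the control $u_i=h_i/a^2$, is a unit-speed path, called an *$a$-geodesic*. Along an extremal, $p\cdot\dot x=1$.

We need one substantial result of sub-Riemannian geometry. It is due to Agrachev and builds on work of Rifford and Trélat.

**Smooth point theorem** ([Ag]; [ABB, Ch. 11], which allows non-constant rank). *Let $b$ be a weight smooth on all of $M$. Let $\Sigma\subset M^*$ be the set of points reached from $o$ by a unique $b$-minimizer, which is a $b$-geodesic along which the endpoint is not conjugate to $o$. Then $\Sigma$ is open and dense, and $V_b$ is smooth on $\Sigma$.*

Here "not conjugate" means that the exponential map has invertible differential at the corresponding covector.

We also use three first-variation facts, valid for paths in a region where $a$ is smooth.

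**(V1)** Let $\phi$ be smooth. If a unit-speed path minimizes $\ell_a-\phi(\text{end})$ among nearby paths with the same start, it lifts to an extremal with final covector $d\phi$. If it minimizes $\phi(\text{start})+\ell_a$ among nearby paths with the same end, it lifts to an extremal with initial covector $d\phi$.

**(V2)** Let $\xi:[0,\delta]\to T^*M$ be an extremal with regular projection, ending over $x$. In coordinates near $x$ there is a constant $C$ such that
$$d_a(\pi\xi'(0),y)\le\delta+p'\cdot(y-x')+C|y-x'|^2$$
for all $y$ near $x$ and all extremals $\xi'$ on $[0,\delta]$ with $\xi'(\delta)=(x',p')$ near $\xi(\delta)$.

To prove these, use the fields $f_i/a$ and the control $\bar u=au$. The length $\int|\bar u|$ is smooth on $L^\infty$ near any control with $|\bar u|=1$, and its variation is $\int\bar u\cdot\delta\bar u$. For any solution $\xi$ of the adjoint equation,
$$\big[\langle\xi,\delta\gamma\rangle\big]_{\rm start}^{\rm end}=\int\sum_i\langle\xi,f_i/a\rangle\,\delta\bar u_i .$$
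Such a $\xi$ is an extremal when $\bar u_i=\langle\xi,f_i/a\rangle$ for all $i$. This gives (V1).

For (V2), which is the argument of [CR], choose $n$ control variations whose endpoint variations form a basis. The implicit function theorem gives a path from $\pi\xi'(0)$ to $y$ whose length is smooth in $(\xi'(\delta),y)$. At $y=x'$ this length equals $\delta$ and has $y$-differential $p'$. Taylor's formula gives (V2).

**(V3)** If $(E_\sigma(t),P_\sigma(t))$ is a smooth family of extremals for a smooth family of weights $a_\sigma$, then
$$\partial_t\langle P,\partial_\sigma E\rangle=-(\partial_\sigma a/a)(E).$$

Indeed, since $P\cdot\dot E=1$, the left side equals $-\partial_xH\cdot\partial_\sigma E-\partial_pH\cdot\partial_\sigma P$. Now differentiate $H_{a_\sigma}(E_\sigma,P_\sigma)=\frac12$ in $\sigma$.

### Fans

A *fan* for $a$ is a smooth family of $a$-extremals $t\mapsto\Lambda(z,t)=(E(z,t),P(z,t))$, with $t>0$ and $z$ in an $(n-1)$-manifold, such that
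$$\partial_z\Lambda\ \text{is injective},\qquad\langle P,\partial_zE\rangle=0,\qquad V_a(E(z,t))\le t.\tag{2}$$
The following lemma is a version of the classical absence of interior conjugate points; compare [Sa] and [RT].

**Lemma 1.** *Let $a$ be smooth on $M^*$ and let $\Lambda$ be a fan for $a$. Suppose that $\gamma=E(z,\cdot)$, with $\gamma(0)=o$, is an $a$-minimizer on $[0,L]$ all of whose subarcs are regular. Let $0<t<L$. Then $\gamma|_{[0,t]}$ is the only $a$-minimizer from $o$ to $\gamma(t)$, and $dE(z,t)$ is invertible.*

*Proof.* Write $\Lambda(z,t)=(x,p)$. Apply (V2) to the reverse of $\gamma|_{[t,L]}$, and use $V_a(y)\ge L-d_a(\gamma(L),y)$. For $y$ near $x$ we obtain
$$V_a(y)\ge t+p\cdot(y-x)-C|y-x|^2,\tag{3}$$
with equality at $x$. By (V1), any minimizer from $o$ to $x$ lifts, on each $[s,t]$ with $s>0$, to an extremal ending at $(x,p)$. This proves uniqueness.

Suppose that $dE(z,t)$ has a nonzero kernel. Since $\langle P,dE\rangle=dt$, there is $v\ne0$ with $\partial_zE\,v=0$. Take a curve $z(r)$ with $z(0)=z$ and $z'(0)=v$, and write $\Lambda(z(r),t)=(x_r,p_r)$. By (2),
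$$x_r=x+O(r^2),\qquad p_r=p+r\eta+O(r^2),\qquad\eta\ne0.$$
Since $p_r\cdot\partial_rx_r=0$, we have $p\cdot\partial_rx_r=O(r^2)$. Hence $p_r\cdot(x_r-x)=O(r^3)$.

Let $y=x-\kappa r\eta$, with $\kappa>0$. Apply (V2) on $[t/2,t]$ and use the last condition in (2). With $C'$ independent of $\kappa$, we get
$$\begin{aligned}V_a(y)&\le t+p_r\cdot(y-x_r)+C'|y-x_r|^2\\&=t+p\cdot(y-x)-(\kappa-C'\kappa^2)r^2|\eta|^2+O(r^3).\end{aligned}$$
This contradicts (3) when $\kappa(C+C')<1$ and $r\neq0$ is small. ∎

## 3. Generic weights have no singular geodesic arcs

For a smooth function $g$ on an open subset of $T^*M$, put
$$w_g(\lambda)=\sum_{j=1}^m(\vec h_jg)(\lambda)\,f_j(\pi\lambda).$$

**Lemma 2.** *There is a countable family $\mathcal G$ of smooth functions, each defined on $T^*M$ over an open subset of a chart, with the following property. For every abnormal lift $\lambda$, there are $g\in\mathcal G$ and a subinterval on which $g(\lambda(t))=0$ and $w_g(\lambda(t))\neq0$.*

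*Proof.* Fix a countable atlas and let $\gamma=\pi\lambda$. Let $r$ be the maximal rank of the $f_i$ along $\gamma$. Restrict to a subinterval and relabel the fields. We may then assume that $\gamma$ lies in a chart, and that $f_1,\dots,f_r$ together with $n-r$ coordinate fields $e_l$ form a frame along $\gamma$. Each chart offers finitely many such choices.

On the open set where these fields form a frame, write
$$f_j=\sum_{i\le r}\alpha_{ji}f_i+\sum_l\phi_{jl}e_l\qquad(1\le j\le m).$$
The $\phi_{jl}$ vanish along $\gamma$. For each choice of chart and frame, put two lists of functions in $\mathcal G$:

- the functions $f_{i_1}\cdots f_{i_s}\phi_{jl}$, with $s\ge0$ and $i_1,\dots,i_s\le r$, pulled back to $T^*M$;
- the functions $\lambda\mapsto\langle\lambda,Y\rangle$, where $Y$ is one of $f_1,\dots,f_r$ or an iterated bracket of them.

*Case 1: some function of the first list does not vanish identically along $\gamma$.* Choose one with $s$ minimal. Then $s\ge1$, so it has the form $f_ig$, with $g$ in the list and $g\circ\gamma\equiv0$. On a subinterval, $dg(w_g)=\sum_j(f_jg)^2>0$.

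*Case 2: all functions of the first list vanish along $\gamma$.* Let $J$ be the ideal they generate in the smooth functions on the base, and let $L=\mathrm{Lie}(f_1,\dots,f_r)$. The ideal $J$ is stable under $L$. Hence $C^\infty\cdot L+J\cdot\mathrm{Vec}$ is a Lie algebra, and it contains every $f_j$. So $L$ spans the tangent space at each point of $\gamma$.

The covector $\lambda$ is nonzero and annihilates the $f_i$. Take a shortest right-nested bracket of $f_1,\dots,f_r$ that $\lambda$ does not annihilate identically. It has the form $[f_i,Y]$, with $\langle\lambda,Y\rangle\equiv0$. Put
$$g=\langle\cdot,Y\rangle,\qquad c_j=(\vec h_jg)(\lambda)=\langle\lambda,[f_j,Y]\rangle.$$
The functions $\phi_{jl}$, $Y\phi_{jl}$ and $h_1(\lambda),\dots,h_r(\lambda)$ vanish along the curve. Therefore $c_j=\sum_{i\le r}\alpha_{ji}c_i$. A covector $\theta$ with $\theta(f_i)=c_i$ for $i\le r$ thus satisfies $\theta(f_j)=c_j$ for all $j$. Hence $\theta(w_g)=\sum c_j^2$, which is positive on a subinterval. ∎

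**Proposition 3.** *Let $N\subset M$ be open. Let $a_-\le a_+$ be positive smooth functions on $N$, and put $\Omega=\{a_-<a_+\}$. Give*
$$[a_-,a_+]=\{a\in C^\infty(N):a_-\le a\le a_+\}$$
*the topology of smooth convergence on compact sets. For a residual set of $a$, we have $a_-<a<a_+$ on $\Omega$, and every $a$-geodesic arc in $\Omega$ is regular.*

The space $[a_-,a_+]$ is closed in a Fréchet space, so its residual subsets are dense.

*Proof.* Convex combinations with $(a_-+a_+)/2$ show that the functions satisfying the strict inequalities on $\Omega$ are dense. They also form a $G_\delta$.

Put $U=a^2/2$. Since $\frac12\sum h_i^2-U=a^2(H_a-\frac12)$, extremals are reparametrized integral curves of the Hamiltonian $\frac12\sum h_i^2-U$. Suppose that the projection of an extremal $(x,p)$ has an abnormal lift $(x,\mu)$. After reparametrization, $(x,p,\mu)$ is an integral curve of the vector field $\Xi_U$ given in coordinates by
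$$\dot x=v:=\sum u_if_i,\qquad\dot p=dU-\sum u_i\,p\,Df_i,\qquad\dot\mu=-\sum u_i\,\mu\,Df_i,$$
where $u_i=p\cdot f_i(x)$. Along this curve $v\ne0$, because $p\cdot v=a^2$.

Let $g=g(x,\mu)$ belong to $\mathcal G$. Then $\Xi_Ug=p\cdot w_g(x,\mu)$. By induction, for $s\ge1$,
$$\Xi_U^{s+1}g=D^sU(x)(v,\dots,v,w_g)+\big(\text{terms involving only derivatives of $U$ of order}<s\big).\tag{4}$$
Put $G_U=(\Xi_U^{s+1}g)_{s=1}^{3n+1}$. By Lemma 2, a singular geodesic arc in $\Omega$ produces, for some $g\in\mathcal G$, a zero of $G_U$ in the open set
$$B_g=\{(x,p,\mu):\ x\in\Omega,\ (x,\mu)\in\operatorname{dom}g,\ v\ne0,\ w_g\ne0\}.$$
This set has dimension $3n$ and does not depend on $a$. It therefore suffices to show, for each compact $Q\subset B_g$, that the condition "$G_U$ has no zero on $Q$" is open and dense. Openness is clear.

For density, we may start with $a$ satisfying the strict inequalities. Choose a cutoff $\rho$, compactly supported in the part of the chart inside $\Omega$, and equal to $1$ near the projection of $Q$. Replace $U$ by $U+\rho R$, where $R$ is a polynomial of degree at most $3n+1$. For small $R$ the new weight stays in $[a_-,a_+]$.

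At a point $(x,p,\mu)$ near $Q$, choose a covector $\theta$ with $\theta(v)\ne0$ and $\theta(w_g)\ne0$. Vary $R$ in the directions $y\mapsto(\theta\cdot(y-x))^s$, for $1\le s\le3n+1$. By (4), the resulting derivatives of $G_{U+\rho R}$ form a triangular matrix with nonzero diagonal.

Thus $(x,p,\mu,R)\mapsto G_{U+\rho R}$ is a submersion to $\mathbb R^{3n+1}$ for $(x,p,\mu)$ near $Q$. Its zero set has smaller dimension than the space of polynomials. Hence, for almost every $R$, there is no zero on $Q$. ∎

## 4. Forcing the initial arc of every minimizer

Choose $\omega\in C^\infty(M)$ with $\omega(o)=0$ and $0<\omega\le\min(\frac12,\frac\varepsilon4)$ on $M^*$. A series of bump functions with small enough coefficients will do.

By Proposition 3, with $N=M$, there is a smooth weight $b$ with $1\le b\le1+\omega$ whose geodesic arcs in $M^*$ are regular. Every $b$-geodesic arc has a subarc in $M^*$, so all of them are regular.

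Put $W=V_b$ and $Z=T_o^*M\cap\{H_b=\frac12\}$. The extremals starting at $z\in Z$ form a fan $\Lambda_b=(E_b,P_b)$. The middle condition in (2) follows from (V3).

Let $\Sigma$ be given by the smooth point theorem. For $y\in\Sigma$, let $\gamma_y$ be the $b$-minimizer from $o$ to $y$. By (V1), it lifts to an extremal ending at $dW(y)$. Let $z_y\in Z$ be the initial covector of this extremal.

The map $y\mapsto(z_y,W(y))$ is a smooth right inverse of $E_b$ between manifolds of dimension $n$. So its image $\tilde\Sigma\subset Z\times(0,\infty)$ is open, and $E_b:\tilde\Sigma\to\Sigma$ is a diffeomorphism. By Lemma 1,
$$(z,t)\in\tilde\Sigma,\quad0<s<t\quad\Longrightarrow\quad(z,s)\in\tilde\Sigma.\tag{5}$$

### The cheap set

Choose $r_j\downarrow0$ such that the spheres $\{W=r_j\}$ are nonempty. Put
$$\omega_j=\min\{\omega(x):r_j/2\le W(x)\le r_j\}>0,\qquad\delta_j=\omega_jr_j/7.$$
Since $\Sigma$ is dense, there is a finite set $\Gamma_j\subset\Sigma\cap\{W\le r_j+\delta_j\}$ such that every point of $\{W=r_j\}$ is within $d_b$-distance $\delta_j$ of $\Gamma_j$.

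For each $y\in\bigcup_j\Gamma_j$, choose a continuous function $\tau_y:Z\to[0,W(y)]$ with $\tau_y(z_y)=W(y)$ and with compact support in $\{z:(z,W(y))\in\tilde\Sigma\}$. Let $\tau=\sup_y\tau_y$. For each $s>0$, only finitely many $\tau_y$ reach the value $s$. Hence $\tau$ is continuous, the supremum is attained, and $\{\tau\ge s\}$ is compact. Define
$$T=\{E_b(z,t):0<t\le\tau(z)\},\qquad T^\circ=\{E_b(z,t):0<t<\tau(z)\}.$$
By (5), all these parameters $(z,t)$ lie in $\tilde\Sigma$. Consequently:

- $T^\circ$ is open;
- $T$ is closed in $M^*$, since each $T\cap\{W\ge s\}$ is compact;
- $T$ contains every $\Gamma_j$;
- for $y\in T$, the interior points of $\gamma_y$ lie in $T^\circ$.

Call a weight $a$ *admissible* if $b\le a\le2b$ and $a=b$ on $T$. For such $a$ and $y\in T$, we have $\ell_a\ge\ell_b$ with equality on $\gamma_y$. Therefore
$$V_a(y)=W(y),\quad\text{and $\gamma_y$ is the only $a$-minimizer from $o$ to $y$}\qquad(y\in T).\tag{6}$$

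**Lemma 4.** *There is an open set $\mathcal U$, with $T\subset\mathcal U\subset M^*$, such that for every admissible $a$, every $a$-minimizer from $o$ to a point of $\mathcal U$ meets $T^\circ$.*

*Proof.* Otherwise there are $y\in T$, points $y_l\to y$, admissible weights $a_l$, and $a_l$-minimizers $\gamma_l$ from $o$ to $y_l$ that avoid $T^\circ$. By (6),
$$\ell_b(\gamma_l)\le V_{a_l}(y_l)\le W(y)+2d_b(y,y_l)\longrightarrow W(y).$$
After reparametrization, a subsequence converges uniformly to a $b$-minimizer from $o$ to $y$. This limit is $\gamma_y$, which meets the open set $T^\circ$. This is a contradiction. ∎

Choose a smooth function $\chi:M^*\to[0,1]$ that vanishes exactly on $T$ and equals $1$ outside $\mathcal U$. Define
$$\mathcal A=\big[\,b(1+\chi\omega),\ b(1+2\chi\omega)\,\big]\subset C^\infty(M^*),\qquad\Omega=M^*\setminus T.$$
Extended by $a(o)=1$, every $a\in\mathcal A$ is an admissible weight, and
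$$1\le a\le(1+\omega)(1+2\omega)\le1+\varepsilon.$$

**Lemma 5.** *For every $a\in\mathcal A$, every $a$-minimizer from $o$ meets $T^\circ$.*

*Proof.* Suppose that $\gamma$ avoids $T^\circ$. Lemma 4, applied to its initial subarcs, shows that it avoids $\mathcal U$. Hence $a\ge b(1+\omega)$ along $\gamma$.

For large $j$, the path passes through a point $x$ with $W(x)=r_j$. Before reaching $x$, it covers $b$-length at least $r_j/2$ inside $\{r_j/2\le W\le r_j\}$. Therefore
$$V_a(x)\ge r_j+\omega_jr_j/2.$$
Now take $y\in\Gamma_j$ with $d_b(x,y)\le\delta_j$. By (6),
$$V_a(x)\le W(y)+2\delta_j\le r_j+3\delta_j<r_j+\omega_jr_j/2,$$
a contradiction. ∎

### A fan containing all minimizers

Let $\mathcal O=\{\tau>0\}\subset Z$. For $a\in\mathcal A$ and $z\in\mathcal O$, set $\Lambda_a(z,t)=\Lambda_b(z,t)$ for $0<t<\tau(z)$. This is an $a$-extremal, because $a=b$ on the open set $T^\circ$. Continue it by the flow of $\vec H_a$ in $T^*M^*$ for as long as it exists.

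The result $\Lambda_a=(E_a,P_a)$ is smooth on an open subset of $\mathcal O\times(0,\infty)$. It is a fan, since the three conditions in (2) propagate along the flow.

By the standard theory of ODEs, $\Lambda_a$ depends continuously on $a\in\mathcal A$, in the $C^\infty$ topology on compact subsets of its domain. It is also smooth in $\sigma$ for finite-dimensional families $a+\sum\sigma_l\beta_l$ with $\beta_l\in C_c^\infty(\Omega)$.

The curve $E_a(z,\cdot)$ determines $z$, because $E_b$ is injective on $\tilde\Sigma$. Denote the set of minimizing parameters by
$$\mathcal M_a=\{(z,t):V_a(E_a(z,t))=t\}.$$

**Proposition 6.** *Let $a\in\mathcal A$.*

1. *Every $a$-minimizer from $o$ equals $E_a(z,\cdot)$ for a unique $z\in\mathcal O$. At times $t>\tau(z)$ it lies in $\Omega$.*
2. *Suppose that $a_l\to a$ in $\mathcal A$, $(z_l,t_l)\in\mathcal M_{a_l}$ and $E_{a_l}(z_l,t_l)\to x\in M^*$. Then a subsequence of $(z_l,t_l)$ converges to some $(z,t)\in\mathcal M_a$ with $E_a(z,t)=x$.*

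*Proof.* 1. Let $\gamma:[0,L]\to M$ be a minimizer from $o$. By Lemma 5, $\gamma(s)=y\in T^\circ$ for some $0<s<L$. By (6), $\gamma|_{[0,s]}=\gamma_y$, and $V_a=W$ near $y$.

Thus $\gamma|_{[s,L]}$ minimizes $W(\text{start})+\ell_a$ among nearby paths with the same end. By (V1), it lifts to the extremal starting at $dW(y)=\Lambda_b(z_y,s)$. Hence $\gamma=E_a(z,\cdot)$ with $z=z_y$.

If $\gamma(t)\in T$, then (6) gives $\gamma|_{[0,t]}=E_b(z',\cdot)$ with $t\le\tau(z')$. Comparing the two expressions at small times gives $z'=z$.

2. The weights converge locally uniformly on all of $M$, since $|a_l-a|\le b\omega$ and $\omega(o)=0$. Hence $t_l\to t=V_a(x)$. Along a subsequence, the minimizers converge uniformly to an $a$-minimizer from $o$ to $x$. By part 1, it is some $E_a(z,\cdot)$.

Fix $0<s<\min(t,\tau(z))$. The points $y_l=E_{a_l}(z_l,s)$ converge to $E_b(z,s)\in T^\circ$. For large $l$, (6) gives $z_l=z_{y_l}$, and $z_{y_l}\to z$. ∎

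## 5. The value function and the feedback

Let $\mathcal R\subset\mathcal A$ be the residual set given by Proposition 3 with $N=M^*$. We prove that **every** $a\in\mathcal R$ satisfies (a), (b) and (d). Let $S$ be the complement of the set of interior points of $a$-minimizers from $o$. Then $o\in S$.

**Proof of (a).** By Proposition 6(1), every subarc of a minimizer from $o$ contains either a $b$-geodesic arc or an $a$-geodesic arc in $\Omega$. Both are regular. ∎

**Proof of (b), and that $S$ is closed.** Let $x\notin S$. By Lemma 1, it has a unique minimizing parameter $(z,t)$, and $E_a$ is a local diffeomorphism there. By Proposition 6(2), the minimizing parameters of points near $x$ are near $(z,t)$. They are therefore given by the local inverse of $E_a$.

It follows that $V$, which is the $t$-component of this inverse, is smooth near $x$, and that $dV\circ E_a=P_a$ by (2). Moreover, all parameters near $(z,t)$ are minimizing. So all points near $x$ are interior points of minimizers, and $S$ is closed.

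Now let $x\in M^*$ be arbitrary. Its minimizing parameters form a compact set, by Proposition 6(2). Apply (V2) to a final subarc of each of these minimizers, and pass to a finite cover. Using Proposition 6(2) once more, we obtain a coordinate neighbourhood of $x$ and a constant $C$ such that
$$V(y)\le V(x')+p'\cdot(y-x')+C|y-x'|^2\tag{7}$$
for all $x',y$ in this neighbourhood and all $(x',p')\in\Lambda_a(\mathcal M_a)$. Hence $V-C|\cdot|^2$ is locally an infimum of affine functions, so it is concave. ∎

**Proof of (d).** By Proposition 6, the projection $\Lambda_a(\mathcal M_a)\to M^*$ is proper and onto. It therefore has a Borel section $x\mapsto p(x)$. For instance, embed $T^*M$ in a Euclidean space and take the lexicographically least point of each fibre. Put
$$k(o)=0,\qquad k_i(x)=-\frac{V(x)}{a(x)^2}\,p(x)\cdot f_i(x),\qquad X=\sum k_if_i.$$
Then $|k|=V/a$ and $p\cdot X=-V$. Off $S$ we have $p=dV$, so $k$ is smooth there.

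*Existence of solutions.* Let $x_0\ne o$, and let $\gamma$ be a minimizer from $o$ to $x_0$. At interior points, $X(\gamma(s))=-s\dot\gamma(s)$. Hence $t\mapsto\gamma(e^{-t}V(x_0))$ is a solution. From $o$, the constant curve is a solution.

*Decay.* Let $x(\cdot)$ be any Carathéodory solution. Its control $k(x(\cdot))$ is measurable and locally bounded. Since $V$ is 1-Lipschitz for $d_a$, the function $V\circ x$ is locally Lipschitz.

Consider a time $t>0$ at which $V\circ x$ is differentiable and $\dot x=X(x)$. If $x(t)\ne o$, then (7) gives a smooth function touching $V$ from above at $x(t)$, with differential $p(x(t))$. Hence
$$(V\circ x)'(t)=p\cdot X=-V(x(t)).$$
If $x(t)=o$, then $V\circ x$ has a minimum at $t$, so again $(V\circ x)'(t)=0=-V(x(t))$. Thus $V(x(t))=e^{-t}V(x(0))$. This gives attractivity and Lyapunov stability.

*Repulsion.* Let $x(0)\ne o$ and $t>0$. Then $x(t)\neq o$, and
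$$\ell_a(x|_{[0,t]})=\int_0^tV(x(s))\,ds=V(x(0))-V(x(t))>0.$$
Follow a minimizer from $o$ to $x(t)$, and then follow $x(\cdot)$ backwards to $x(0)$. This path has length $V(x(0))$, so it is minimizing. It has $x(t)$ as an interior point, so $x(t)\notin S$. ∎

## 6. The size of the singular set

Call a set *thin* if it is covered by finitely many smooth images of the closed $(n-1)$-ball. The closure of a thin set is thin. For $a\in\mathcal A$, let $D_a$ be the set of points reached from $o$ by at least two $a$-minimizers.

**Lemma 7.** *For $a\in\mathcal R$, we have $S\setminus\{o\}\subset\overline{D_a}$.*

*Proof.* On $M^*\setminus\overline{D_a}$, every point has a unique minimizing parameter. The resulting map to $\mathcal O\times(0,\infty)$ is injective, and it is continuous by Proposition 6(2). By invariance of domain, its image is open. Each of these minimizers can therefore be prolonged as a minimizer. ∎

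**Proposition 8.** *For every compact $K\subset M^*$, the set of $a\in\mathcal A$ for which $D_a\cap K$ is thin contains an open dense subset of $\mathcal A$.*

*Proof.* Fix $a\in\mathcal R$. It suffices to find nonempty open sets of suitable weights arbitrarily close to $a$. For $a'\in\mathcal A$, put
$$\mathcal C_{a'}=\{(z_1,z_2,t):\ (z_1,t),(z_2,t)\in\mathcal M_{a'},\ E_{a'}(z_1,t)=E_{a'}(z_2,t)\in K\}.$$
Here $z_1=z_2$ is allowed. By Proposition 6(2), $\mathcal C_a$ is compact, and every neighbourhood of it contains $\mathcal C_{a'}$ for all $a'$ near $a$.

Call $(z_1,z_2,t)$ a *double point* of $a'$ if $z_1\ne z_2$ and $E_{a'}(z_1,t)=E_{a'}(z_2,t)$. We shall describe the double points near $\mathcal C_a$ by systems of $n$ equations in $2n-1$ unknowns.

**Step 1: generating functions.** Let $(z_0,t_0)\in\mathcal M_a$. Choose coordinates $(y,\zeta)\in\mathbb R^{n-1}\times\mathbb R$, centred at $E_a(z_0,t_0)$, in which $P_a(z_0,t_0)=d\zeta$. Write nearby covectors as $\nu\,(d\zeta-q\cdot dy)$, with $\nu>0$. Then $(y,\zeta,q)$ are local coordinates on $\{H_a=\frac12\}$.

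At fixed $t$, condition (2) gives $d\zeta=q\cdot dy$ along the fan. Put $A=\partial_zq$ and $B=\partial_zy$ at $(z_0,t_0)$. It follows that $A^{\mathsf T}B$ is symmetric and that $\ker A\cap\ker B=0$. Hence
$$(A+iB)^*(A+iB)=A^{\mathsf T}A+B^{\mathsf T}B$$
is positive definite. So the polynomial $\det(A+cB)$ is not identically zero.

Replacing $\zeta$ by $\zeta+c|y|^2/2$ replaces $q$ by $q+cy$. We may therefore assume that $A$ is invertible.

For all $a'$ near $a$, we can now use $(q,t)$ in place of $(z,t)$ on a fixed neighbourhood. The function $F_{a'}(q,t)=q\cdot y-\zeta$ satisfies $\nabla_qF_{a'}=y$. Thus
$$E_{a'}=\big(\nabla_qF_{a'},\ q\cdot\nabla_qF_{a'}-F_{a'}\big).\tag{8}$$

**Step 2: varying the generating function.** Suppose that $\gamma=E_a(z_0,\cdot)$ satisfies $\gamma(t_0)\in\Omega$. Fix $s_0<t_0$ with $\gamma(s_0)\in\Omega$.

*Claim.* Every smooth germ at $q=0$ has the form $\partial_\sigma F_{a+\sigma\beta}(\cdot,t_0)|_{\sigma=0}$, for some $\beta\in C_c^\infty(\Omega)$ supported arbitrarily close to $\gamma(s_0)$.

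Differentiate $F=q\cdot y-\zeta$ in $\sigma$ at fixed $(z,t)$. Using $\nabla_qF=y$ and (V3), we find that the derivative of $F$ at fixed $(q,t_0)$ is
$$\partial_\sigma F=-\frac1\nu\langle P,\partial_\sigma E\rangle=\frac1\nu\int_0^{t_0}\frac\beta a\big(E_a(z,s)\big)\,ds.$$
By Lemma 1, $E_a$ maps a small product neighbourhood $O\times I$ of $(z_0,s_0)$ diffeomorphically into $\Omega$. Define $\beta$ by
$$(\beta/a)(E_a(z,s))=\psi(z)\rho(s)\quad\text{on }O\times I,$$
and by $\beta=0$ elsewhere. Here $\rho\in C_c^\infty(I)$ has integral $1$, and $\psi\in C_c^\infty(O)$ has any prescribed germ at $z_0$.

Since $\gamma$ is injective on $[0,t_0]$, the compact sets $\gamma(\operatorname{supp}\rho)$ and $\gamma([0,t_0]\setminus I)$ are disjoint. Take the support of $\psi$ small. Then for $z$ near $z_0$ the integrand vanishes outside $I$, and the integral equals $\psi(z)$. This proves the claim.

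**Step 3: local equations.** Let $(z_1,z_2,t_0)\in\mathcal C_a$, with endpoint $x$. There are three cases.

*(i) $z_1=z_2$ and $x\in T$.* Then $t_0\le\tau(z_1)$. By continuity, $dE_a(z_1,t_0)=dE_b(z_1,t_0)$, which is invertible. So a fixed neighbourhood of the triple contains no double point of any $a'$ near $a$.

*(ii) $z_1\ne z_2$.* Then $x\in\Omega$, by (6). Use the coordinates of Step 1 near $(z_1,t_0)$, and for $z$ near $z_2$ set
$$\Psi_{a'}(q,z,t)=E_{a'}(q,t)-E_{a'}(z,t)\in\mathbb R^n.$$
Nearby double points are zeros of $\Psi_{a'}$.

By the uniqueness in Lemma 1, the interior points of the first minimizer do not lie on the second. We can therefore apply Step 2 to the first minimizer, with supports disjoint from the second. Realize the germs $1,q_1,\dots,q_{n-1}$. By (8), the corresponding derivatives of $\Psi$ span $\mathbb R^n$ at $(0,z_2,t_0)$.

*(iii) $z_1=z_2$ and $x\in\Omega$.* Use the coordinates of Step 1, and abbreviate $F=F_{a'}(\cdot,t)$. For $e\in\mathbb S^{n-2}$ and small $r\in\mathbb R$, set
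$$\Psi_{a'}(q,t,e,r)=\left(\int_0^1D^2F(q+sre)\,e\,ds,\ \int_0^1s(1-s)\,D^3F(q+sre)(e,e,e)\,ds\right)\in\mathbb R^n.$$

Suppose that $(q,t)$ and $(q+re,t)$, with $r>0$, have the same image under $E_{a'}$. By (8), $\nabla F$ takes the same value at both points, so the first component of $\Psi_{a'}$ vanishes. Also by (8), the function $\varphi(s)=F(q+sre)$ satisfies $\varphi'(0)=\varphi'(1)=\varphi(1)-\varphi(0)$. The second component then vanishes, by the identity
$$\int_0^1s(1-s)\varphi'''(s)\,ds=\varphi'(0)+\varphi'(1)-2\big(\varphi(1)-\varphi(0)\big).$$
So nearby double points again give zeros of $\Psi_{a'}$.

On the compact set $\{q=0,\ t=t_0,\ r=0\}$ we have
$$\Psi=\big(D^2F(0)e,\ \tfrac16D^3F(0)(e,e,e)\big).$$
By Step 2, realize all monomials in $q$ of degree two and three. The corresponding derivatives of $\Psi$ span $\mathbb R^n$ for every $e$.

In each of the cases (ii) and (iii), the domain of $\Psi$ has dimension $2n-1$. The spanning property persists on a compact neighbourhood $Q$ of the point or compact set considered. We can then choose a neighbourhood of the triple $(z_1,z_2,t_0)$ in which every double point of every $a'$ near $a$ gives a zero of $\Psi_{a'}$ in $Q$.

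**Step 4: transversality.** Cover $\mathcal C_a$ by finitely many of the neighbourhoods from Step 3. They also cover $\mathcal C_{a'}$ for $a'$ near $a$.

Let $\beta_1,\dots,\beta_J$ be all the perturbations used for this cover, and put $a_\sigma=a+\sum\sigma_l\beta_l$. For small $\sigma$ we have $a_\sigma\in\mathcal A$, because $a$ satisfies the strict inequalities on $\Omega$.

For small $\sigma$, each of the finitely many maps $\Psi_{a_\sigma}$ is submersive in $\sigma$ near its set $Q$. By the parametric transversality theorem, for almost every small $\sigma$ each $\Psi_{a_\sigma}$ has surjective differential at all its zeros in $Q$. Since the sets $Q$ are compact, this remains true for all $a'$ in a neighbourhood of such an $a_\sigma$.

For these $a'$, the zeros in each $Q$ form a compact subset of a manifold of dimension $n-1$. Their images under $E_{a'}(q,t)$ cover $D_{a'}\cap K$. Hence $D_{a'}\cap K$ is thin. ∎

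## 7. Proof of the theorems

**Theorem B.** Exhaust $M^*$ by compact sets $K_j$ with $K_j\subset\operatorname{int}K_{j+1}$. By Proposition 8 and Baire's theorem, there is $a\in\mathcal R$ such that $D_a\cap K_j$ is thin for every $j$. Section 5 gives (a), (b) and (d). By Lemma 7,
$$S\cap K_j\subset\overline{D_a\cap K_{j+1}},$$
which gives (c). ∎

**Theorem A.** Choose a complete Riemannian metric on $M$, and put $\varphi=(1+\sum|f_i|^2)^{-1/2}$. The fields $\varphi f_i$ are bracket-generating. Their control distance dominates the Riemannian distance and induces the same topology, so it is complete.

If $k$ is the feedback given by Theorem B for these fields, then $\varphi k$ is an SRS feedback for (1). The assertions about $S$ follow from (c).

Finally, a bracket-generating distribution is spanned by finitely many global sections $f_i$. If $k$ is an SRS feedback for them, then $\sum k_if_i$ is an SRS section. ∎

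Given a metric on the distribution, the sections $f_i$ can be chosen to induce it [ABB, §3.1.4]. So Theorem B applies to every complete sub-Riemannian manifold.

### Sharpness

*The dimension $n-1$ cannot be lowered in general.* Suppose that an SRS feedback has $\mathcal H^{n-1}(S)=0$. Then any loop can be perturbed off $S\cup\{o\}$. By repulsion, the closed-loop flow deforms this loop continuously. By compactness, attractivity and stability, the flow carries it into a coordinate ball around $o$. Hence $M$ is simply connected.

*The weight in Theorem B cannot in general be smooth at $o$.* For an Engel distribution and any smooth metric, short singular arcs from $o$ are minimizing [LS]. This would contradict (a).
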